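\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\bits}{\{0,1\}}
\newcommand{\USTCONN}{\mathsf{USTCONN}}
\newcommand{\STCONN}{\mathsf{STCONN}}
\newcommand{\BMM}{\mathsf{BMM}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\dom}{dom}

\title{Tight $\mathsf{AC}^0$ Size--Depth Tradeoffs for Small-Distance Connectivity\\ via Nested Table Functions}
\author{Claude}
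\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the size of depth-$d$ circuits that decide whether two given vertices of an $n$-vertex graph are within distance $k$. Repeated matrix powering gives size $n^{O(k^{1/\lfloor d/2\rfloor})}$. The lower bound of Chen, Oliveira, Servedio, and Tan from 2016 is $n^{\Omega(k^{1/d}/d)}$, which leaves a quadratic gap in the exponent.

We close this gap for small distances. For every fixed $d\ge2$ and all sufficiently large $k\le(\log n)^{\lfloor d/2\rfloor}$, the minimum size is $n^{\Theta_d(k^{1/\lfloor d/2\rfloor})}$. The result is unconditional and allows negations. It holds for undirected graphs, for directed graphs, and for iterated Boolean matrix multiplication.

Our starting point is Lin's projection of table functions into subgraph problems, which gives lower bounds at depth three. We nest the tables and use the minterm count behind that bound inside a switching lemma. Each level of tables then removes two layers of the circuit.
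\end{abstract}

\tableofcontents

\section{Introduction}

How many layers does a circuit need to follow a short path? We consider three forms of this task.

\begin{definition}[The three target problems]\label{def:targets}
\leavevmode
\begin{enumerate}[label=(\roman*),itemsep=2pt]
\item $\USTCONN_{n,k}$ takes the adjacency bits of an undirected graph on $[n]$. It accepts when some path of at most $k$ edges joins vertex $1$ to vertex $2$.
\item $\STCONN_{n,k}$ is the same problem for directed graphs.
\item $\BMM_{n,k}$ takes $k$ Boolean $n\times n$ matrices and outputs entry $(1,1)$ of their Boolean product.
\end{enumerate}
\end{definition}

Our circuits are nonuniform and have AND and OR gates of unbounded fan-in. Inputs may be negated, and size is the number of gates.

An OR of ANDs can guess and check $v$ consecutive steps of a path using $n^{O(v)}$ gates. Stacking $\Delta$ such pairs of layers reaches distance $v^\Delta$. This spends two layers on each factor $v$ of distance. For graphs of in-degree and out-degree at most one, a single layer per factor suffices~\cite{Ros24}, and the lower bound of~\cite{COST16} for general graphs also accounts for only one. Our main contribution is to show that general graphs need both layers.

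\subsection{Main results}

Put $\Delta:=\lfloor d/2\rfloor$. Theorem~\ref{thm:main} shows that every depth-$d$ circuit for any of the three targets has size
\begin{equation}\label{eq:intro}
n^{\Omega(K/d)},\qquad\text{where } K:=\min\Bigl\{k^{1/\Delta},\ \frac{\log n}{d}\Bigr\},
\end{equation}
once $K/d$ exceeds an absolute constant. The implied constant is also absolute, so $d$ may grow with $n$. Table~\ref{tab:results} compares this with the earlier bounds.

\begin{table}[htbp]
\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
Result & Regime & Size & Type\\
\midrule
Appendix~\ref{app:upper} (folklore) & $k\le n$ & $n^{O(k^{1/\Delta})}$ & Upper bound\\
\cite{COST16} & $k\le n^{1/5}$ & $n^{\Omega(k^{1/d}/d)}$ & Lower bound\\
Theorem~\ref{thm:main} & $k^{1/\Delta}\le(\log n)/d$ & $n^{\Omega(k^{1/\Delta}/d)}$ & Lower bound\\
Corollary~\ref{cor:tight} & Fixed $d$, $k\le(\log n)^{\Delta}$ & $n^{\Theta_d(k^{1/\Delta})}$ & Tight\\
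\bottomrule
\end{tabular}
\caption{Depth-$d$ circuit size for distance-$k$ connectivity. The last two rows assume that $k$ is sufficiently large in terms of $d$.}
\label{tab:results}
\end{table}

At depths four and five, for example, the exponent is of order $\sqrt k$. The bound of~\cite{COST16} gives $k^{1/4}$ and $k^{1/5}$, respectively.

We do not determine the exponent when $k$ is much larger than $(\log n)^\Delta$. At fixed depth, \eqref{eq:intro} stops growing there, and the bound of~\cite{COST16} overtakes it at $k$ of order $(\log n)^d$. Section~\ref{sec:outlook} identifies the step that limits the range.

\subsection{Technical Overview}

\paragraph{The source function.} A \emph{table} has $u$ rows of $w$ bits, and it is true when every row contains a $1$. Our source function is a read-once formula with $\Delta$ levels of tables, one inside another. Reading AND as series composition and OR as parallel composition turns it into a graph in which every terminal-to-terminal path has $2u^\Delta$ edges. This is a depth-zero projection to all three targets. It therefore suffices to show that the source needs size about $w^{\Omega(u)}$ at depth $2\Delta+1$.

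\paragraph{Restricting a level of tables.} We keep one random position in each row and set the other bits to $0$. A table is then described by a symbol in $\bits^u$, and it is true only on the all-one symbol $\top$. We leave a few tables free and give each of the others a random symbol different from $\top$.

The usual proof of a switching lemma needs to satisfy a term by fixing its free coordinates. Our restriction never assigns $\top$, so that proof fails for a term that requires $\top$. We show that it still works for functions that are \emph{lowerable}: in an accepted input, each $\top$ can be replaced by some other symbol without losing acceptance.

\paragraph{Removing two layers.} Suppose that the lower gates have become decision trees of depth less than $u$. Up to negation, the next two layers form an OR of CNFs whose clauses have fewer than $u$ literals. A short clause misses some row of every table. Hence the negation of each CNF is lowerable, and the first layer switches.

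For the second layer, the CNFs themselves must be lowerable. If a CNF cannot be lowered at some table, then the $u$ random positions in that table form a minterm of the CNF, with the other tables fixed. A CNF with short clauses has at most $u^u$ minterms of size $u$, whereas there are $w^u$ choices of positions. The difficulty is that the values of the other free tables may depend on the positions. We recover the few values that matter from auxiliary decision trees (Lemma~\ref{lem:lower}). The second layer then switches under the same level of tables.

\subsection{Related work}

\paragraph{Lower bounds for small distances.} Ajtai proved that polynomial size and constant depth do not suffice when $k\to\infty$~\cite{Ajt89}. Beame, Impagliazzo, and Pitassi obtained size $n^{k^{\exp(-O(d))}}$~\cite{BIP98}. The closest work is that of Chen, Oliveira, Servedio, and Tan~\cite{COST16}. They introduced read-once formulas with small AND fan-in and large OR fan-in, together with the series-parallel reduction that we use. Our source is a variant of their skewed Sipser function. Each of their random projections removes an AND level and an OR level from the formula, but only one layer from the circuit.

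\paragraph{Formulas and graphs of degree one.} For $k\le\log\log n$, Rossman proved an $n^{\Omega(\log k)}$ lower bound for small-depth formulas~\cite{Ros18}, and Kush and Rossman improved its constant~\cite{KR20}. Rossman later studied products of matrices with at most one $1$ in each row and column~\cite{Ros24}. These products have formulas of depth $d+1$ and size $n^{O(dk^{1/d})}$. For $k\le\log\log n$, he proves a matching monotone lower bound and a lower bound of $n^{\Omega(dk^{1/2d})}$ with negations. His upper bound shows that such instances cannot yield our exponent. Together with Corollary~\ref{cor:tight}, it shows that general matrices have a strictly larger exponent at every fixed depth $d\ge3$, once $k$ is large.

\paragraph{Table functions and switching.} Lin projects table functions into colored subgraph isomorphism to obtain depth-three lower bounds with a linear exponent~\cite[Sec.~3.4]{Lin26}. His argument extends the minterm count of H{\aa}stad, Jukna, and Pudl\'ak~\cite{HJP95}. The case $d=3$ of our result can also be derived from that table bound and the series-parallel reduction, so the new content is $d\ge4$. Our switching lemma adapts Razborov's encoding proof~\cite{Raz95} of H{\aa}stad's lemma~\cite{Has86}. Identifying variables after a restriction follows~\cite{RST15,COST16}. To our knowledge, the lowering condition and the two-layer step are new.

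\section{A Common Projection Framework}

We fix conventions, define the source function, and project it to the three targets.

\subsection{Notation and preliminaries}

\paragraph{Circuits.} Logarithms have base two, and $[n]:=\{1,\ldots,n\}$. The leaves of a circuit are literals and constants. A \emph{node} is a leaf or a gate. Leaves have \emph{height} $0$, and a gate has height one more than its highest child. The depth of a circuit is the height of its output. We write $\size_d(f)$ for the least number of gates in a circuit of depth at most $d$ for $f$.

\paragraph{Projections.} We write $f\le_{\mathrm{proj}}g$ if $f$ results from $g$ by replacing each variable with a constant or a literal. Making this replacement at the leaves of a circuit shows that $\size_d(g)\ge\size_d(f)$.

\paragraph{Decision trees.} A decision tree over an alphabet $\Sigma$ queries one coordinate at each internal node and has $|\Sigma|$ branches there. If a function has a Boolean decision tree of depth less than $u$, then both it and its negation have CNFs with fewer than $u$ literals per clause. We call such CNFs \emph{narrow}.

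\subsection{The source function: nested tables}

Fix integers $u$ and $w$, and define $W$ and $\eps$, by
\begin{equation}\label{eq:params}
u\ge2,\qquad w\ge2^{14u},\qquad W:=2w^3,\qquad \eps:=w^{-u/2}.
\end{equation}
We will use the estimates
\begin{equation}\label{eq:eps}
\Bigl(\frac{2^{7u}}{w}\Bigr)^{u}\le\eps
\qquad\text{and}\qquad
e^{-w/4}\le\eps .
\end{equation}
The first holds because $2^{7u}\le\sqrt w$. The second follows from $\frac u2\ln w\le(\log w)^2/28\le w/4$.

\begin{definition}[Nested table function]\label{def:source}
A \emph{table} is the formula $\bigwedge_{i\in[u]}\bigvee_{j\in[w]}x_{i,j}$. Consider a formula whose bottom gates are ORs of $w$ variables. To \emph{expand} it by a formula $\Gamma$, replace each bottom gate by an OR of $W$ copies of $\Gamma$, all on fresh variables.

Let $\Phi_0$ be an OR of $w$ variables, and let $\Phi_\ell$ be $\Phi_{\ell-1}$ expanded by a table. The source $\Psi_\Delta$ is $\Phi_\Delta$ expanded by $x_1\wedge x_2$.
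\end{definition}

The formula $\Psi_\Delta$ has depth $2\Delta+2$. Since $2\le u\le w/2$, its number of variables is
\begin{equation}\label{eq:N}
N:=2W(uW)^\Delta\le w^{4\Delta+4}.
\end{equation}

\subsection{Source-to-target transfer}

\begin{theorem}[Source-to-target projections]\label{thm:proj}
If $N\le n$ and $2u^\Delta\le k$, then $\Psi_\Delta\le_{\mathrm{proj}}Q$ for each $Q\in\{\USTCONN_{n,k},\STCONN_{n,k},\BMM_{n,k}\}$.
\end{theorem}

\begin{proof}
Give each subformula a graph with two terminals. A variable gives one edge, which is present when the variable is $1$. An AND gate composes the graphs of its children in series, and an OR gate composes them in parallel. The children of a gate all have the same shape. Hence each graph is layered, with the terminals alone in the first and last layers.

We claim that a true subformula has a path between its terminals that uses one present edge per step through the layers. We also claim that a false subformula leaves its terminals disconnected, even if directions are ignored. Both claims follow by induction. A simple path between the terminals crosses every part of a series composition, and it stays inside one part of a parallel composition.

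The graph of $\Psi_\Delta$ has $2u^\Delta+1$ layers. It has no parallel edges, because the bottom gates are ANDs. It is connected, contains a cycle, and has $N$ edges, so it has at most $N$ vertices.

For $\USTCONN$ and $\STCONN$, place this graph on $[n]$ with terminals $1$ and $2$, and set all other adjacency bits to $0$. In the directed case, orient the edges from the first layer toward the last. For $\BMM$, number the vertices within each layer, giving both terminals the number $1$. Let the $i$th matrix record the edges between the $i$th layer and the next, and use identity matrices for the remaining $k-2u^\Delta$ factors.
\end{proof}

\section{Lower Bounds}

We first prove a switching lemma for restrictions that avoid one symbol. We then apply it to one level of tables, iterate over the levels, and transfer the result to the targets.

\subsection{Switching without the top symbol}

Let $\Sigma$ be a finite alphabet with two distinguished symbols $\top\ne\zero$, and let $I$ be a finite index set. A \emph{term} is a partial map from $I$ to $\Sigma$, and its \emph{width} is the size of its domain. An ordered list $L$ of terms defines a function $f_L$ on $\Sigma^I$, which accepts $z$ when $z$ extends some term of $L$.

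A \emph{restriction} is a partial map from $I$ to $\Sigma\setminus\{\top\}$. Indices outside its domain are \emph{free}. Under the distribution $\Rcal_p$, each index is independently free with probability $p$ and otherwise receives a uniform symbol from $\Sigma\setminus\{\top\}$.

\paragraph{The search tree.} A term is \emph{eligible} at a partial assignment $\alpha$ if it is consistent with $\alpha$ and assigns $\top$ to no index outside $\dom\alpha$. The decision tree $\Tcal(L,\rho)$ starts with $\alpha=\rho$ and repeats the following stage.
\begin{enumerate}[itemsep=1pt]
\item If no term is eligible at $\alpha$, reject. Otherwise let $T$ be the first eligible term.
\item If $\dom T\subseteq\dom\alpha$, accept and name $T$.
\item Otherwise query the indices of $\dom T\setminus\dom\alpha$ in a fixed order, and add the answers to $\alpha$.
\end{enumerate}
Answers range over all of $\Sigma$, including $\top$. This tree need not compute $f_L$, so we treat its depth and its correctness separately.

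\begin{lemma}[Depth of the search tree]\label{lem:depth}
Suppose that all terms of $L$ have width at most $r$, and that $p\le1/2$. Then for every $s\ge1$,
\[
\Pr_{\rho\sim\Rcal_p}\bigl[\Tcal(L,\rho)\text{ has depth at least }s\bigr]\le\bigl(4r|\Sigma|^2p\bigr)^s .
\]
\end{lemma}

\begin{proof}
For each $\rho$ with a deep tree, fix a path and cut it after $s$ queries. Suppose that these queries occur in stages $1,\ldots,m$. Let stage $j$ start from $\alpha_j$, select the term $T_j$, and query the nonempty set $A_j$. Only $A_m$ can be cut short.

Extend $\rho$ to $\rho^*$ by assigning each $A_j$ as $T_j$ does. By eligibility, none of these values is $\top$. Thus $\rho^*$ is a restriction, and
\[
\frac{\Pr[\rho]}{\Pr[\rho^*]}=\Bigl(\frac{p(|\Sigma|-1)}{1-p}\Bigr)^s\le(2|\Sigma|p)^s .
\]
For each query, record its position in the selected term, its answer, and whether it is the last recorded query of its stage. There are at most $(2r|\Sigma|)^s$ such records. It remains to show that $\rho^*$ and the record determine $\rho$.

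Suppose that $A_1,\ldots,A_{j-1}$ have been recovered. Let $\beta_j$ be $\rho^*$ with the values on these sets replaced by the recorded answers. Then $\beta_j$ extends $\alpha_j$ by symbols other than $\top$. Hence every term eligible at $\beta_j$ is eligible at $\alpha_j$.

The term $T_j$ is eligible at $\beta_j$. Indeed, it is eligible at $\alpha_j$, it agrees with $\beta_j$ on $A_j$, and its domain avoids every later set $A_{j'}$. Therefore $T_j$ is the first term eligible at $\beta_j$, and the record now gives $A_j$. Freeing $A_1\cup\cdots\cup A_m$ in $\rho^*$ recovers $\rho$.
\end{proof}

Write $z^{b\to a}$ for $z$ with coordinate $b$ replaced by $a$. The \emph{weight} of a total assignment $z$ extending $\rho$ is the number of free indices $b$ with $z_b\ne\zero$.

\begin{definition}[Lowerable function]
A function $f:\Sigma^I\to\bits$ is \emph{lowerable} if, whenever $f(z)=1$ and $z_b=\top$, some $a\ne\top$ satisfies $f(z^{b\to a})=1$. It is \emph{$m$-lowerable under $\rho$} if this holds for all extensions $z$ of $\rho$ of weight at most $m$.
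\end{definition}

Both properties are preserved by taking ORs.

\begin{lemma}[Correctness of the search tree]\label{lem:correct}
Suppose that the terms of $L$ have width at most $r$, that $\Tcal(L,\rho)$ has depth at most $s$, and that $f_L$ is $(r+s)$-lowerable under $\rho$. Then the tree computes $f_L$ on all extensions of $\rho$. Whenever it accepts, the input extends the named term.
\end{lemma}

\begin{proof}
At an accepting leaf, $\alpha$ extends the named term, so the output is correct.

Consider a rejecting leaf $\alpha$, and suppose that $f_L$ accepts some extension of $\alpha$. Then some term $T$ is consistent with $\alpha$. Extend $\alpha\cup T$ by $\zero$ on all remaining indices. This gives an accepted extension of $\rho$ of weight at most $r+s$.

Lower its $\top$ symbols outside $\dom\alpha$ one at a time. The weight never increases, so every step is permitted. We reach an accepted extension of $\alpha$ with no $\top$ outside $\dom\alpha$. A term that it extends is eligible at $\alpha$, contradicting the rejection.
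\end{proof}

\subsection{Lowering a narrow CNF}

Now let $I$ index $M\ge1$ disjoint tables, with variables $x_{b,i,j}$ for $b\in I$, $i\in[u]$, and $j\in[w]$. Take
\[
\Sigma:=\bits^u,\qquad \top:=1^u,\qquad \zero:=0^u .
\]
A \emph{placement} $\pi$ chooses a column $\pi_b(i)\in[w]$ for each row $i$ of each table $b$. For $z\in\Sigma^I$, let $x^\pi(z)$ be the input that has $x_{b,i,\pi_b(i)}=z_b(i)$ and all other variables $0$. Table $b$ is true on this input exactly when $z_b=\top$. For a function $g$ of the table variables, put $g^\pi(z):=g(x^\pi(z))$.

\begin{lemma}[The negation of a narrow CNF]\label{lem:negation}
For every narrow CNF $C$ and every placement $\pi$, the function $\neg C^\pi$ is lowerable. It equals $f_L$ for a list $L=L(C,\pi)$ of terms of width less than $u$, each labeled by a clause that it falsifies.
\end{lemma}

\begin{proof}
For each clause, list in a fixed order all assignments of symbols to the tables it mentions that make it false. This gives $L$.

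Suppose that $x^\pi(z)$ falsifies a clause and that $z_b=\top$. The clause has fewer than $u$ literals, so it mentions no variable from some row $i$ of table $b$. Changing $z_b(i)$ to $0$ leaves the clause false.
\end{proof}

The CNF itself need not be lowerable, since it could be the AND of the $u$ placed variables of one table. The next lemma shows that a random placement makes such behavior unlikely. Its proof recovers the placed variables one at a time from falsified clauses, as in the minterm count of~\cite{HJP95,Lin26}.

\begin{lemma}[Lowering a narrow CNF]\label{lem:lower}
Let $C$ be a narrow CNF. Choose a uniform placement $\pi$ and, independently, $\rho\sim\Rcal_{1/w^2}$. Then $C^\pi$ is $2u$-lowerable under $\rho$ with probability at least $1-2M\eps$.
\end{lemma}

\begin{proof}
Say that table $b$ is \emph{stuck} if some extension $z$ of $\rho$ of weight at most $2u$ satisfies
\begin{equation}\label{eq:stuck}
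z_b=\top,\qquad C^\pi(z)=1,\qquad C^\pi(z^{b\to a})=0\quad\text{for all }a\ne\top .
\end{equation}
By a union bound, it suffices to show that a fixed table $b$ is stuck with probability at most $2\eps$. Write $\pi_{-b}$ and $\rho_{-b}$ for the choices made on the other tables.

\emph{Auxiliary trees.} Let $Z$ be a set of variables of table $b$ with at most one variable in each row. Let $C_Z$ be obtained from $C$ by setting the variables in $Z$ to $1$ and the rest of table $b$ to $0$. This is a narrow CNF on the other tables, and we label each of its clauses by the clause of $C$ it came from. Put
\[
\Tcal_Z:=\Tcal\bigl(L(C_Z,\pi_{-b}),\rho_{-b}\bigr).
\]
These trees do not depend on $\pi_b$. By Lemmas~\ref{lem:correct} and~\ref{lem:negation}, $\Tcal_Z$ accepts exactly when $C_Z$ is false, and it then identifies a falsified clause.

There are $(w+1)^u$ sets $Z$. By Lemma~\ref{lem:depth} and~\eqref{eq:eps}, the probability that some $\Tcal_Z$ has depth at least $u$ is at most
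\[
(w+1)^u\Bigl(\frac{4u\,4^u}{w^2}\Bigr)^u\le\Bigl(\frac{8u\,4^u}{w}\Bigr)^u\le\eps .
\]
Fix $\rho$ and $\pi_{-b}$ for which all these trees have depth less than $u$. The placement $\pi_b$ is still uniform on $[w]^u$.

\emph{Recovering the placement.} Suppose that $\pi_b$ makes $b$ stuck, and fix $z$ as in~\eqref{eq:stuck}. Let $U:=\{x_{b,i,\pi_b(i)}:i\in[u]\}$. Start with $Z=\varnothing$, and repeat the following step while $Z$ is a proper subset of $U$.

By~\eqref{eq:stuck}, the CNF $C_Z$ is false when the other tables are set according to $z$. Run $\Tcal_Z$ on $z$ to obtain a clause of $C$ that is false on this input. The clause becomes true when the variables of $U\setminus Z$ are raised to $1$, because $C^\pi(z)=1$. It therefore contains a positive literal from $U\setminus Z$. Add that variable to $Z$.

After $u$ steps we have $Z=U$, which determines $\pi_b$.

\emph{Counting.} The process can be replayed from two records, without knowing $z$ or $\pi_b$.
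\begin{itemize}[itemsep=2pt]
\item The first gives the position of the chosen literal in each of the $u$ clauses. There are at most $u^u$ possibilities.
\item The second gives the answer to each query of a table that has not been queried earlier in the process. There are at most $u^2$ such queries, and at most $2u$ answers differ from $\zero$. Listing the positions and values of these answers gives at most $(u^2\,2^u)^{2u}$ possibilities.
\end{itemize}
Since $u\le2^u$, at most $u^u(u^2\,2^u)^{2u}\le2^{7u^2}$ placements $\pi_b$ make $b$ stuck. Their probability is at most $(2^{7u}/w)^u\le\eps$.
\end{proof}

\subsection{Removing two layers}

\begin{lemma}[Two-layer switching]\label{lem:two}
Let $\Fcal$ be a family of at most $2S$ narrow CNFs on $M$ tables. Let $g_1,\ldots,g_S$ be ORs of members of $\Fcal$. Choose a uniform placement $\pi$ and, independently, $\rho\sim\Rcal_{1/w^2}$. With probability at least $1-7SM\eps$, every $g_i^\pi$ is computed on the extensions of $\rho$ by a decision tree over $\Sigma$ of depth less than $u$.
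\end{lemma}

\begin{proof}
Sample $\rho_1\sim\Rcal_{1/w}$, and then sample $\rho_2\sim\Rcal_{1/w}$ on the tables that $\rho_1$ leaves free. Their union $\rho$ has distribution $\Rcal_{1/w^2}$ and is independent of $\pi$. For terms of width less than $u$ and $p=1/w$, Lemma~\ref{lem:depth} bounds the probability of depth at least $u$ by $(4u\,4^u/w)^u\le\eps$.

\emph{The first layer.} For $C\in\Fcal$, the tree $\Tcal(L(C,\pi),\rho_1)$ computes $\neg C^\pi$ on the extensions of $\rho_1$, by Lemmas~\ref{lem:correct} and~\ref{lem:negation}. Except with probability $2S\eps$, all these trees have depth less than $u$. In that case, the rejecting leaves of the tree for $C$ express $C^\pi$ as an OR of terms of width less than $u$ on the free tables. Concatenating these terms over the CNFs in $g_i$ gives a list $L_i$ for $g_i^\pi$ restricted by $\rho_1$.

\emph{The second layer.} The lists $L_i$ depend only on $\pi$ and $\rho_1$. Except with probability $S\eps$, every tree $\Tcal(L_i,\rho_2)$ therefore has depth less than $u$.

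\emph{Correctness.} By Lemma~\ref{lem:lower}, except with probability $4SM\eps$, every $C^\pi$ with $C\in\Fcal$ is $2u$-lowerable under $\rho$. The same then holds for every $g_i^\pi$. Equivalently, $f_{L_i}$ is $2u$-lowerable under $\rho_2$. Lemma~\ref{lem:correct} now shows that $\Tcal(L_i,\rho_2)$ computes $g_i^\pi$ on the extensions of $\rho$.

The three failure probabilities sum to at most $7SM\eps$.
\end{proof}

\subsection{The source lower bound}

\begin{theorem}[Nested tables]\label{thm:source}
Let $u,w$ satisfy~\eqref{eq:params}, let $\Delta\ge1$, and let $N$ be as in~\eqref{eq:N}. Then
\[
\size_{2\Delta+1}(\Psi_\Delta)>\frac{w^{u/2}}{10N}-2N-2 .
\]
\end{theorem}

\begin{proof}
Suppose that a circuit of depth at most $2\Delta+1$ violates the bound. Counting $2N$ literals and two constants, it has at most $S$ nodes for some $S$ with $10SN\eps\le1$. We prove the following statement by induction on $\ell=0,\ldots,\Delta$.
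\begin{quote}
Some projection turns $\Psi_\Delta$ into $\Phi_{\Delta-\ell}$ and gives every node of height at most $2\ell+1$ a Boolean decision tree of depth less than $u$.
\end{quote}
At $\ell=\Delta$, the output computes an OR of $w$ variables by a tree of depth less than $u<w$, which is impossible.

\paragraph{Undoing one expansion.} Both parts of the induction use the same operation. Suppose that the current formula is $\Phi_j$ expanded by $\Gamma$, where $\Gamma$ is either a table or $x_1\wedge x_2$. Each copy $b$ of $\Gamma$ is described by a symbol $z_b$, and it is true exactly when $z_b=\top$. For tables, this description uses a placement.

Draw $\rho\sim\Rcal_{1/w^2}$ on the copies. Every fixed copy is false. Each OR gate directly above the copies has $W=2w^3$ children, of which $2w$ are free in expectation. By the Chernoff bound, fewer than $w$ are free with probability at most $e^{-w/4}\le\eps$. There are at most $N$ such gates. Except with probability $N\eps$, each therefore has at least $w$ free children.

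In that case, select $w$ free children of each gate. For a selected copy $b$, set all bits of $z_b$ equal to one new variable $y_b$. Set the other free symbols to $\zero$. This is a projection, and it turns the formula into $\Phi_j$. A decision tree over the free symbols becomes a Boolean decision tree in the variables $y_b$ of no greater depth.

\paragraph{The bottom layer.} For $\ell=0$, take $\Gamma=x_1\wedge x_2$, with $\Sigma=\bits^2$, $\top=11$, and $\zero=00$. Up to negation, a gate of height one is an OR of literals and constants. It is thus given by terms of width at most one. It is lowerable, because a literal reads only one of the two bits of a symbol.

By Lemmas~\ref{lem:depth} and~\ref{lem:correct}, the gate has a tree of depth less than $u$ under $\rho$, except with probability $(64/w^2)^u\le\eps$. Since $(S+N)\eps<1$, some $\rho$ works for all these gates and also undoes the expansion. Leaves have trees of depth at most $1<u$.

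\paragraph{Two more layers.} Assume the statement for some $\ell<\Delta$, and put $h:=2\ell+1$. The current formula $\Phi_{\Delta-\ell}$ has $M\le N$ tables at its bottom level. Let $\Fcal$ contain the following narrow CNFs.
\begin{itemize}[itemsep=2pt]
\item For each node of height at most $h$, include one for the node and one for its negation.
\item For each AND gate of height $h+1$, include the conjunction of the CNFs of its children.
\item For each OR gate of height $h+1$, include the conjunction of the CNFs of the negations of its children.
\end{itemize}
Then $|\Fcal|\le2S$.

Every OR gate of height at most $h+2$ is an OR of members of $\Fcal$. Indeed, each child is either represented in $\Fcal$ or is an OR of nodes of height at most $h$. Dually, the negation of every AND gate of height at most $h+2$ is an OR of members of $\Fcal$.

Apply Lemma~\ref{lem:two} to these functions. Since $7SM\eps+N\eps<1$, some choice of $\pi$ and $\rho$ satisfies its conclusion and also undoes the expansion. The formula becomes $\Phi_{\Delta-\ell-1}$, and every node of height at most $h+2$ has a tree of depth less than $u$. This completes the induction.
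\end{proof}

\subsection{Transfer to the three targets}

\begin{theorem}[Lower bound at every depth]\label{thm:main}
Let $n,k,d\ge2$, and put $\Delta:=\lfloor d/2\rfloor$ and $K:=\min\{k^{1/\Delta},(\log n)/d\}$. If $K\ge10^5d$, then each $Q\in\{\USTCONN_{n,k},\STCONN_{n,k},\BMM_{n,k}\}$ satisfies
\[
\size_d(Q)\ge n^{K/(10^4d)} .
\]
\end{theorem}

\begin{proof}
Choose
\[
w:=\lfloor n^{1/(4d)}\rfloor,\qquad u:=\lfloor K/112\rfloor .
\]
Since $\log n\ge Kd$, we have $n^{1/(4d)}\ge4$. Hence $w\ge n^{1/(8d)}\ge2^{K/8}\ge2^{14u}$. Also $u\ge K/224\ge2$, so~\eqref{eq:params} holds.

The source fits in the targets. By~\eqref{eq:N} and $\Delta+1\le d$, we have $N\le w^{4d}\le n$. Moreover, $2u^\Delta\le(2u)^\Delta\le K^\Delta\le k$.

Since $d\le2\Delta+1$, Theorems~\ref{thm:proj} and~\ref{thm:source} give
\[
\size_d(Q)\ge\frac{w^{u/2}}{10n}-2n-2\ge n^{K/(3584d)-2}-2n-2 .
\]
For $K/d\ge10^5$, the exponent $K/(3584d)-2$ is at least $K/(10^4d)+2$. The claimed bound follows.
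\end{proof}

\begin{corollary}[The exponent at every fixed depth]\label{cor:tight}
Fix $d\ge2$ and put $\Delta:=\lfloor d/2\rfloor$. For $(10^5d^2)^\Delta\le k\le(\log n)^\Delta$, each of the three targets $Q$ satisfies
\[
\size_d(Q)=n^{\Theta_d(k^{1/\Delta})}.
\]
\end{corollary}

\begin{proof}
In this range $K\ge k^{1/\Delta}/d\ge10^5d$, so Theorem~\ref{thm:main} gives the lower bound. Appendix~\ref{app:upper} gives the upper bound.
\end{proof}

\subsection{Longer distances}\label{sec:outlook}

The restriction on $k$ comes from the condition $w\ge2^{14u}$. Lemma~\ref{lem:lower} supplies one lower symbol that a CNF accepts, and a fixed table receives that particular symbol with probability about $2^{-u}$. The switching argument needs this to exceed the probability that a table stays free, which is polynomial in $1/w$. Our proof therefore applies only while $u=O(\log w)$. It leaves the following question open.

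\begin{problem}
For fixed $d\ge4$, is there a $\delta>0$ such that $\size_d(\STCONN_{n,k})=n^{\Theta_d(k^{1/\lfloor d/2\rfloor})}$ for all sufficiently large $k\le n^\delta$?
\end{problem}

\section{AI Disclosure}

This paper, including its proofs, was written by an AI system. It has not been refereed or formally verified.

\appendix
\section{Upper Bounds and Comparison}\label{app:upper}

We recall the standard circuits that our lower bounds match.

\paragraph{Matrix products.} Put $v:=\lceil k^{1/\Delta}\rceil$. Arrange the $k$ matrices, in order, as the leaves of a tree of height at most $\Delta$ in which each internal node has between $2$ and $v$ children. The tree has fewer than $k$ internal nodes. Each computes the product of its children, using an OR of at most $n^{v-1}$ ANDs for each of the $n^2$ entries. The resulting monotone circuit has depth at most $2\Delta\le d$ and at most $2kn^{v+1}$ gates.

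\paragraph{Connectivity.} Apply this circuit to $k$ copies of the adjacency matrix with its diagonal set to $1$, and read entry $(1,2)$. This works for both directed and undirected graphs. In the range of Corollary~\ref{cor:tight}, the size is $n^{O_d(k^{1/\Delta})}$.

\paragraph{The source function.} In $\Psi_\Delta$, distribute one level of fan-in-$u$ AND gates over the ORs below it, and merge adjacent gates of the same type. This gives depth $2\Delta$ and size $O(NW^u)=N\cdot w^{O(u)}$. Hence, when $u$ is a sufficiently large multiple of $\Delta$ or larger, Theorem~\ref{thm:source} is optimal for the source up to a constant factor in the exponent.

\end{document}
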